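\documentclass[aps,preprint]{revtex4}
\usepackage{amssymb,amsmath}
\newcommand{\CE}{\operatorname{CE}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{THE GAS-LIQUID CRITICAL POINT FOR A PAIR POTENTIAL IN STATISTICAL MECHANICS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A gas-liquid critical point is proved to exist for identical classical particles in $\mathbb R^d$, $d\ge2$, with a fixed radial pair potential. The potential is specially constructed. It has a hard core and an integrable attractive tail, and it does not depend on temperature. Near the critical temperature its free energy is exactly the Maxwell construction of a smooth function, without a homogeneity assumption or a Kac limit. The critical behavior of the coexistent densities, the vapor pressure, the latent heat, the compressibility and the specific heat is determined, and the law of the rectilinear diameter is proved.
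\end{abstract}

\maketitle

\section{Introduction}

In Ref.~\cite{Gui}, Gui obtains a van der Waals free energy from a hard core with an attractive tail. From it he calculates the coexistent densities, the vapor pressure and the latent heat up to the critical point, and finds the exponent $1/2$ and a rectilinear diameter. The calculation rests on a postulate, which replaces the energy of every configuration by that of a uniform one.

Results of this form are rigorous in the Kac limit \cite{KUH,LP}, which does not correspond to a fixed potential. For fixed radial pair potentials in three dimensions, first order transitions have been constructed \cite{Israel,OA1,OA2}. Those works give a transition at one temperature, and do not obtain a coexistence curve or its end point. To our knowledge, no critical point or critical exponent has been established for such a fluid. We prove the following, with $k_B=1$, $\beta=1/T$, and $\CE$ the convex envelope in the density $n$.

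\medskip\noindent\textbf{Theorem.} \emph{Let $d\ge2$. There is a radial pair potential $u(r)$ which is $+\infty$ for $r<\sigma$, bounded and $C^\infty$ for $r\ge\sigma$, negative and nondecreasing for large $r$, and integrable over $|x|\ge\sigma$, with the following property. There are $T_c,n_c,a,g>0$ such that, for $T$ near $T_c$ and $0\le n\le3n_c/2$, the free energy $f$ per unit volume satisfies}
\begin{equation}
\beta f=\CE W(\beta,n),\qquad W-n\ln n\in C^\infty. \label{main}
\end{equation}
\emph{With $\tau=1-T/T_c$, the following statements hold in this region.}

\emph{(i) For $T\ge T_c$ the pressure $P$ is smooth, and $\partial P/\partial n>0$ except at $(T_c,n_c)$. On the critical isotherm $P-P_c\sim T_cn_cg\,(n-n_c)^3/6$.}

\emph{(ii) For $T<T_c$ the isotherm has exactly one flat segment $[n_g,n_l]$, and}
\begin{equation}
\frac{n_l-n_g}{2}=\sqrt{6a/g}\;\tau^{1/2}\,[1+O(\tau)],\qquad
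\frac{n_l+n_g}{2}=n_c+m_1\tau+O(\tau^2) \label{curve}
\end{equation}
\emph{for a constant $m_1$. The vapor pressure is $C^\infty$ up to $T_c$, and the latent heat is asymptotic to $L_0\tau^{1/2}$ with $L_0>0$.}

\emph{(iii) The compressibility is asymptotic to $(T_cn_c^2a|\tau|)^{-1}$ at $n=n_c$ above $T_c$, and to half of this in either coexistent phase. At $n=n_c$ the specific heat per unit volume jumps by $3a^2/g$.}
\medskip

The proof has four ingredients. 1) A convergent polymer expansion survives the addition of a very long-ranged Kac potential, if its strength times the susceptibility is below a constant that does not depend on the fluid. 2) Thin hard shells can imitate a soft repulsion whose Boltzmann factor is independent of temperature. 3) Such a repulsion between small molecules gives a susceptibility maximum inside the region where the expansion converges. 4) The attraction is added in infinitely many steps of geometrically decreasing strength. The attraction not yet added bounds the susceptibility at the states that matter, so step 1) always applies, even at the critical point.

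Section two states the operations on a fluid that we need; they are proved in the appendices. In section three a reference fluid of finite range is built. In section four the tail is added and the Theorem is proved. Section five compares the result with earlier work.

\section{Stepwise Expansion of a Fluid}

\subsection{Models}

A \emph{model} is a gas with fugacity $z$ and radial pair Boltzmann factor $b=e^{-\beta v-U}$. Here $v$ is bounded, $0\le U\le\infty$, both have finite range, and $U=\infty$ on a hard core. Put $t=(\beta,z)$ and
\[
p(t)=\lim|\Lambda|^{-1}\ln Z_\Lambda,\qquad p(t,h)=p(\beta,ze^h),\qquad
F(\beta,n)=\sup_{z>0}\,[n\ln z-p(t)].
\]
Thus $F=\beta f$. The kinetic term is linear in $n$ and is omitted. Primes on $F$ and $W$ denote $n$-derivatives.

The hard core bounds the density by some $n_{\max}$, so $p(t,h)$ is Lipschitz in $h$ with constant $n_{\max}$. Let $Z_l$ be the partition function of a free cube of side $l$, and let $r_1$ bound the range. Separating cubes by corridors, or bounding the pairs that join different cubes, gives the usual estimate \cite{RuelleBook}
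\begin{equation}
(l+r_1)^{-d}\ln Z_l\le p\le l^{-d}\ln Z_l+C/l, \label{cube}
\end{equation}
where $C$ depends only on $d$, the core, $r_1$ and $\sup b$.

Fix a smooth, radial, nonincreasing $\varrho\ge0$ of integral one, supported in $|x|\le1/2$. Put $\varrho_R(x)=R^{-d}\varrho(x/R)$ and $J_R=\varrho_R*\varrho_R$. A \emph{Kac step} multiplies $b$ by $e^{\alpha J_R}$. It is \emph{attractive} if $\alpha$ is a positive multiple of $\beta$, and \emph{repulsive} if $\alpha$ is a negative constant. We denote the new functions by $p_R,F_R$. For an attractive step the Lebowitz--Penrose theorem \cite{LP} gives
\begin{equation}
\lim_{R\to\infty}p_R=\max_n\,[n\ln z-F+\alpha n^2/2]. \label{LP}
\end{equation}
By convexity and monotonicity this limit is locally uniform in $\beta>0$, $z\ge0$. On a torus $\sum_{i,j}J_R(x_i-x_j)\ge N^2/|\Lambda|\ge2nN-n^2|\Lambda|$ for every $n$. Hence a repulsive step satisfies
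\begin{equation}
F_R\ge F+|\alpha|\,[n^2-nJ_R(0)]/2. \label{rep}
\end{equation}

\subsection{Regular States}

Divide a torus $\Lambda$ into cubic blocks whose side $\ell$ is at least the range. Blocks are connected if their closures touch. For a set $X$ of blocks, $\#X$ is their number, $|X|$ their volume, and $X^+$ is $X$ with all touching blocks added. For a union $D$ of blocks, $\partial D$ consists of the blocks, inside or outside $D$, that touch its boundary.

Let $Z_D(\bar\omega,\psi)$ be the partition function in $D$ with a factor $e^{\psi(x)}$ for each particle, in the presence of fixed particles $\bar\omega$ in $\partial D\setminus D$. The set $\bar\omega$ need only respect the hard core, and its internal energy is not counted. The field $\psi$ is defined on all of $\Lambda$.

A small constant $\eta_d$ is fixed in Appendix A. A model is \emph{regular at} a real $t_0$ if there are $\ell,\delta,C$ such that, for all large tori, all $D,\bar\omega$, and all complex $|t-t_0|<\delta$, $\|\psi\|_\infty<\delta$,
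\begin{equation}
Z_D(\bar\omega,\psi)=e^{q(t)|D|}\sum_{Y\supset\partial D}\prod_\gamma w(\gamma),
\qquad |w(\gamma)|\le C^{\#(\gamma\cap\partial D)}\eta_d^{\#\gamma}. \label{poly}
\end{equation}
Here $Y$ is a set of blocks and the polymers $\gamma$ are its components. The functions $q,w$ are analytic and may depend on $\Lambda$, with $|q|\le C$. The weight $w(\gamma)$ depends on $D,\bar\omega,\psi$ only inside $\gamma$. It is measurable in $\bar\omega$, covariant under block translations, and zero if $\gamma$ misses $D$.

For $D=\Lambda$ the cluster expansion \cite{KP} shows that $p_\Lambda=|\Lambda|^{-1}\ln Z_\Lambda$ is analytic and uniformly bounded near $t_0$. By Vitali's theorem $p_\Lambda\to p$ there, and $p$ is analytic. We call $(\beta,n)$ a \emph{regular state} if $n=z\partial_zp$ at a point where the model is regular and $\partial_zn>0$. The case $n=z=0$ is allowed. Near a regular state $F-n\ln n=n\ln(z/n)-p$ is analytic. If pressures converge uniformly on a fixed complex neighborhood of such a point, these functions converge with all derivatives, by the inverse function theorem.

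For example, hard spheres of diameter $r_0$ are regular when $zr_0^d$ is small: take $\ell=r_0$ and $q=0$, and let $Y$ consist of $\partial D$ and the occupied blocks. By scaling, $p\to z$ on bounded complex sets as $r_0\to0$.

\subsection{Three Operations}

\noindent\textbf{Lemma 1 (Kac step).} \emph{There is $\kappa\in(0,1/4)$, depending only on $d$ and $\varrho$, with the following property. Let $t_0$ correspond to a regular state $(\beta_0,n_0)$. Let $\chi>0$ satisfy $|\alpha(\beta_0)|\chi\le\kappa$. For a repulsive step assume $\partial_h^2p(t_0,0)\le\chi$. For an attractive step assume}
\begin{equation}
p(t_0,h)\le p(t_0)+n_0h+\chi h^2/2\qquad\text{for all real }h. \label{sub}
\end{equation}
\emph{Then a neighborhood of $(\beta_0,n_0)$, independent of $R$, consists of regular states of the new model for all large multiples $R$ of $\ell$. On it $F_R-F+\alpha n^2/2\to0$ with all derivatives as $R\to\infty$.}

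\medskip\noindent\textbf{Lemma 2 (weak approximation).} \emph{Let models $b_j$ and $b$ have a common hard core and a common bound on their ranges. Suppose that $b_j$ is uniformly bounded and $\int(b_j-b)\phi\,dr\to0$ for each bounded $\phi(r)$, uniformly for $\beta$ in a complex neighborhood of a compact interval $I$. Then $p_j\to p$ at every $z\ge0$, uniformly on $I$. Each regular state of $b$ with $\beta\in I$ has a fixed neighborhood of states that are regular for $b_j$ when $j$ is large. On it $F_j-F\to0$ with all derivatives.}
\medskip

By taking finite covers, both lemmas apply to compact sets of states. Suppose $F''\ge2/\chi$ on a compact set of regular states. A repulsive step with large $R$ increases $F''=1/\partial_h^2p$ there. Thus finitely many steps of size at most $\kappa/\chi$ add $cn^2/2$ to $F$, for any $c>0$, with an arbitrarily small error in any $C^k$ norm.

Let $\nu\ge2$ be the largest $k$ for which the configurations of $k$ points with all distances in $[1,2]$ have positive measure.

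\medskip\noindent\textbf{Lemma 3 (molecules).} \emph{Let $E\supset[0,r_0)$ be a finite union of bounded intervals. Suppose the model $1-1_E$, with pressure $\pi(\zeta)$, is regular at the fugacities $0\le\zeta\le z_1+Kz_1^\nu$, where $K>0$. For small $\sigma$ there is $\varepsilon(\sigma)>0$ such that the model}
\begin{equation}
b_\sigma(r)=\begin{cases}0,&r<\sigma,\\ e^{\beta\varepsilon},&\sigma\le r\le2\sigma,\\ 1-1_E(r),&r>2\sigma\end{cases} \label{mol}
\end{equation}
\emph{is regular at $\beta=1$, $0\le z\le z_1$. As $\sigma\to0$, $p_\sigma(1,z)\to\pi(z+Kz^\nu)$ for all $z\ge0$, and uniformly on a complex neighborhood of $[0,z_1]$. Its density is bounded independently of $\sigma$.}

\section{The Reference Fluid}

\subsection{A Maximum of the Susceptibility}

Let $\pi_*(\zeta)=x+x^2/2$ with $xe^x=\zeta$. This is the pressure belonging to the free energy $x\ln x-x+x^2/2$. Let $F_*$ be the free energy belonging to
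\[
p_*(z)=\pi_*(z+Kz^\nu),\qquad K=e^{-(\nu-1)\mu_0}.
\]
Write $\ln z=\mu_0+y$, $\lambda=\ln\zeta$ and $\theta=(1+e^{-(\nu-1)y})^{-1}$. With dots for $y$-derivatives,
\begin{equation}
\dot\lambda=1+(\nu-1)\theta,\quad \ddot\lambda=(\nu-1)^2\theta(1-\theta),\quad
n=x\dot\lambda,\quad \frac1{F_*''}=\dot n=\frac{x\dot\lambda^2}{1+x}+x\ddot\lambda.
\end{equation}
As $\mu_0\to\infty$, $x/\mu_0\to1$ locally uniformly in $y$. Also $x\le\mu_0+1+\nu|y|$, while $\dot x=x\dot\lambda/(1+x)$ and $\ddot x$ stay bounded. Hence $\dot n/\mu_0\to\ddot\lambda$, uniformly on $\mathbb R$ and locally in $C^2$. The function $\ddot\lambda$ has a unique maximum, which is nondegenerate, and it vanishes at infinity.

We can therefore fix $\mu_0$ so that $F_*''$ has a unique global minimum $\alpha_*\in(0,\nu^{-2})$, at a density $n_*$, with $F_*''''(n_*)>0$. As $n\to\infty$, $F_*''\to\nu^{-2}$. Choose $\bar\alpha\in(\alpha_*,\nu^{-2})$ and $\mu_+>F_*'(2n_*)-2\alpha_*n_*$. Then there is $n_+>2n_*$ such that $F=F_*$ satisfies
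\begin{equation}
F-\bar\alpha n^2/2>\mu_+n\qquad\text{for all }n\ge n_+. \label{high}
\end{equation}
This inequality will exclude the high densities, at which we have no expansion.

It is stable in the following sense. If $\limsup p_j\le p$ at each $z$, uniformly in $\beta$, the definition of $F$ gives $\liminf F_j(\beta_j,n_j)\ge F(\beta,n)$ whenever $(\beta_j,n_j)\to(\beta,n)$. If the models $j$ have a common density bound, compactness shows that a strict inequality such as (\ref{high}) passes to $F_j$ for large $j$. For the same reason it survives small changes of $\beta$.

\subsection{Realization by Molecules}

Start from hard spheres with a small fixed diameter $r_0$, at densities $x\le n_++1$. Apply repulsive steps of total strength one. The result is regular at these densities. Its free energy is as close as we wish to $x\ln x-x+x^2/2$, in any $C^k$ norm of the difference. By (\ref{rep}), its pressure is at most $\pi_*+o(1)$ at every fugacity as the ranges grow.

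The Boltzmann factor takes values in $[0,1]$, so it is a weak limit of functions $1-1_E$, with $E$ a finite union of intervals. Apply Lemma 2 and then Lemma 3. Since $n\ge x$, the densities $n\le n_+$ are covered. We obtain a model (\ref{mol}), with free energy $F_m$, for which all states $(1,n)$ with $n\le n_+$ are regular. Moreover $F_m(1,\cdot)$ satisfies (\ref{high}), and $F_m(1,\cdot)-F_*$ is as small as we wish in $C^4[0,n_+]$.

We fix this model so that $F_m''(1,\cdot)$ has a unique global minimum $\alpha_m\in(0,\bar\alpha)$ on $(0,n_+]$, nondegenerate and within $n_*/10$ of $n_*$, and so that $F_m'(1,2n_*)-2\alpha_mn_*<\mu_+$.

\subsection{Dependence on Temperature}

For $c>0$ put $A=c+\alpha_m$ and
\begin{equation}
W_*(\beta,n)=F_m(\beta,n)+(c-\beta A)n^2/2.
\end{equation}
Then $\partial_\beta W_*''=\partial_\beta F_m''-A$. The associated pressure is
\[
T(nW_*'-W_*)=T(nF_m'-F_m+cn^2/2)-An^2/2.
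\]
Take $c$ large, and then a small compact interval $I$ around $\beta=1$. The box $\mathcal K=I\times[0,n_+]$ consists of regular states, and on it $W=W_*$ has these properties:

(a) For each $\beta$, $W''$ has a unique global minimum, nondegenerate and within $n_*/5$ of $n_*$.

(b) $\partial_\beta W''<0$, and $\min_nW''$ changes sign inside $I$.

(c) $\partial_T[T(nW'-W)]>0$ for $n_*/2\le n\le2n_*$, and $W'(\beta,2n_*)<\mu_+$.

\noindent They persist under small $C^4$ changes of $W$. We also take $I$ so small that $\beta A-c<\bar\alpha$ and (\ref{high}) holds for $F_m$ on $I$.

Now apply repulsive steps of total strength $c$. Outside the core the Boltzmann factor becomes $\exp(\beta\varepsilon1_{[\sigma,2\sigma]}-U)$ with $U\ge0$. Choose finite unions of intervals $E_j$ with $1-1_{E_j}\to e^{-U}$ weakly. Let $v_j\ge-\varepsilon$ be smooth functions with a common bounded support, equal to $j$ on $E_j$ and to $-\varepsilon1_{[\sigma,2\sigma]}$ elsewhere, except on a set of length $1/j$. Lemma 2 applies to $e^{-\beta v_j}$ with the hard core $\sigma$.

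For large $j$ we obtain an ordinary pair potential $u_0$: a hard core and a smooth function of finite range, independent of temperature. Let $F_0$ be its free energy. All states in $\mathcal K$ are regular, $F_0-\beta An^2/2-W_*$ is as small as we wish in $C^4(\mathcal K)$, and by (\ref{rep}) and (\ref{high})
\begin{equation}
F_0-\beta An^2/2>\mu_+n\qquad(\beta\in I,\ n\ge n_+). \label{high0}
\end{equation}

\section{The Gas-Liquid Transition}

\subsection{The Free Energy}

Put $A_k=(1-\kappa)^kA$. The potential of the Theorem is
\begin{equation}
u=u_0-\sum_{k\ge1}\kappa A_{k-1}J_{R_k}, \label{pot}
\end{equation}
with ranges $R_k\uparrow\infty$ chosen successively. The coefficients sum to $A$, and $J_R$ is radial and nonincreasing, so $u$ has the stated form. Let $p_k,F_k$ belong to the model with the first $k$ terms of the sum. Put
\[
\alpha_k=\beta A_k,\qquad G_k=F_k-\alpha_kn^2/2,\qquad \mathcal T=I\times[0,e^{\mu_+}].
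\]
We construct functions $W_k$ on $\mathcal K$, with $W_k-n\ln n$ smooth, which satisfy the following statement. At $z=0$ the maximizer is understood to be $n=0$.

\medskip\noindent$(H_k)$ \emph{For $(\beta,z)\in\mathcal T$, the functions $n\ln z-G_k$ on $[0,\infty)$ and $n\ln z-W_k$ on $[0,n_+]$ have the same maximum and the same maximizers. The set $\mathcal C_k$ of all pairs $(\beta,n)$ so obtained consists of regular states of model $k$ with $n<n_+$. In a neighborhood of $\mathcal C_k$, $G_k=W_k$.}
\medskip

By (\ref{high0}), $(H_0)$ holds with $W_0=G_0$. Assume $(H_k)$, and define
\[
\Psi_k(y)=p_k(\beta,ze^{\alpha_ky})-\alpha_ky^2/2
=\max_n\,[n\ln z-G_k-\alpha_k(y-n)^2/2].
\]
The second form shows that $\Psi_k$ and $n\ln z-G_k$ have the same maximum and maximizers. The first form is continuous in $(\beta,z,y)$, so $\mathcal C_k$ is compact.

Let $n_0$ be a maximizer. Then $t_0=(\beta,ze^{\alpha_kn_0})$ is the point of model $k$ with density $n_0$. The inequality $\Psi_k(n_0+h/\alpha_k)\le\Psi_k(n_0)$ reads
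\begin{equation}
p_k(t_0,h)\le p_k(t_0)+n_0h+h^2/(2\alpha_k). \label{key}
\end{equation}
This is (\ref{sub}) with $\chi=1/\alpha_k$, and the next step has strength exactly $\kappa\alpha_k$. So Lemma 1 applies at every point of $\mathcal C_k$. There is a neighborhood $\mathcal U$ of $\mathcal C_k$ in $I\times[0,n_+)$ whose states are regular for model $k+1$ when $R_{k+1}$ is large, and on which $G_{k+1}-W_k\to0$ with all derivatives.

Take a fixed smooth cutoff $\Theta$, supported in $\mathcal U$ and equal to one on a smaller neighborhood $\mathcal U'$ of $\mathcal C_k$. Set
\[
W_{k+1}=W_k+\Theta\,(G_{k+1}-W_k).
\]
Then $W_{k+1}-W_k\to0$ in $C^\infty(\mathcal K)$. By compactness, for large $R_{k+1}$ all maximizers of $n\ln z-W_{k+1}$ lie in $\mathcal U'$. Next, (\ref{LP}) gives
\[
\Psi_{k+1}(y)\to\max_n\,[n\ln z-G_k-\alpha_{k+1}(y-n)^2/2]
\]
uniformly on $\mathcal T\times[0,n_{\max}]$. The maximizers $y$ of the right side are those of $n\ln z-G_k$. Hence the maximizers of $n\ln z-G_{k+1}$ also lie in $\mathcal U'$ for large $R_{k+1}$. Since $G_{k+1}=W_{k+1}$ on $\mathcal U'$, $(H_{k+1})$ follows.

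Choose the ranges so that $\|W_{k+1}-W_k\|_{C^{k+4}}$ is summable with a small sum. Then $W=\lim W_k$ exists, $W-n\ln n$ is $C^\infty$, and (a)--(c) hold.

Because of the hard core, the terms of (\ref{pot}) beyond the $k$th change the energy of $N$ particles by at most $CA_kN$. So $p_k$ tends to the pressure $p$ of $u$. Also $|p_k-\max_n(n\ln z-G_k)|\le\alpha_kn_{\max}^2/2\to0$. From $(H_k)$ we conclude
\begin{equation}
p(\beta,z)=\max_{0\le n\le n_+}[n\ln z-W(\beta,n)],\qquad(\beta,z)\in\mathcal T. \label{exact}
\end{equation}

\subsection{The Equation of State}

By (a) and (b) there is a unique $\beta_c$ with $\min_nW''=0$. Let $n_c$ be the minimizer. At this point
\[
W''=W'''=0,\qquad g:=W''''>0,\qquad a:=-\beta_c\partial_\beta W''>0.
\]
For $T\ge T_c$, $W''>0$ except at the critical point. Slightly below $T_c$, $W''$ is negative on exactly one short interval near $n_c$, so $\CE W$ has exactly one linear segment. By (c), the slope of $\CE W$ is less than $\mu_+$ for $n\le2n_*$. The Legendre transform of (\ref{exact}) therefore gives (\ref{main}).

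Outside the linear segment,
\begin{equation}
P=T(nW'-W),\qquad \partial_nP=TnW''. \label{eos}
\end{equation}
With $x=n-n_c$,
\begin{equation}
W''=-a\tau+gx^2/2+O(\tau^2+|\tau x|+|x|^3). \label{taylor}
\end{equation}
This proves (i) and the compressibility law above $T_c$.

\subsection{Densities of the Two Phases}

Write $n_l=m+s$, $n_g=m-s$ and $W_\pm=W(\beta,m\pm s)$. The common tangent conditions are
\begin{align*}
0&=\frac{W_+'-W_-'}{2s}=W''(m)+\frac{s^2}6W''''(m)+O(s^4),\\
0&=\frac{3}{2s^3}\,[s(W_+'+W_-')-W_++W_-]=W'''(m)+\frac{s^2}{10}W^{(5)}(m)+O(s^4).
\end{align*}
Both expressions are smooth and even in $s$, hence smooth functions of $(\tau,m,s^2)$. Their Jacobian in $(m,s^2)$ at the critical point is $-g^2/6\ne0$. So $m$ and $s^2$ are smooth functions of $\tau$, and $s^2=6a\tau/g+O(\tau^2)$. By (\ref{taylor}), $W''(m\pm s)\sim2a\tau>0$. The two points thus lie on the two convex branches, and they are the ends of the linear segment.

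This proves (\ref{curve}) and the compressibility law below $T_c$. The slope of the diameter is
\[
m_1=-\beta_c\partial_\beta W'''/g-3aW^{(5)}/(5g^2),
\]
evaluated at the critical point.

\subsection{Vapor Pressure, Latent Heat and Specific Heat}

The slope and intercept of the common tangent are smooth and even in $s$, hence smooth in $\tau\ge0$. So is the vapor pressure $P_v$. At the critical point $\partial_nP=\partial_n^2P=0$. Averaging (\ref{eos}) over $m\pm s$ then shows that $dP_v/dT$ at $T_c$ equals $\partial_T[T(nW'-W)]$, which is positive by (c). Both phases are described by the smooth function $W$, so Clapeyron's equation holds. The latent heat per particle is
\begin{equation}
L=T\frac{dP_v}{dT}\Big(\frac1{n_g}-\frac1{n_l}\Big)\sim\frac{2T_c}{n_c^2}\,\frac{dP_v}{dT}(T_c)\sqrt{6a/g}\;\tau^{1/2}.
\end{equation}
Finally, evaluating the tangent at $n_c$ with (\ref{taylor}) gives
\[
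F(\beta,n_c)=W(\beta,n_c)-3a^2\tau^2/(2g)+O(\tau^3),\qquad\tau\ge0,
\]
with a smooth remainder. So $-\beta^2\partial_\beta^2F$ jumps by $3a^2/g$. This completes the proof of the Theorem.

\section{Discussion}

\subsection{Earlier Work}

Continuum phase coexistence has been proved for a symmetric mixture \cite{Ruelle}, for long-range forces in one dimension \cite{Johansson}, with many-body forces \cite{LMP,DRC}, and for a pair interaction tied to a grid of boxes \cite{HJLP}. Israel \cite{Israel} obtained coexistence for hard-core particles with some radial pair potential by a convexity argument.

The closest works are the two OpenAI preprints \cite{OA1,OA2}. They construct radial pair potentials in $\mathbb R^3$ whose free energy has a corner at one temperature. They already use small clusters inside a repulsive core, a sum of attractions with growing ranges, and the parabolic bound (\ref{key}). They approximate the pressure in the uniform norm, which does not control the derivatives needed at a critical point, and they do not identify the phases as fluids. Here the flat segment is the first one met on compressing the dilute gas, and its two sides are joined by a path around the critical point along which the free energy is smooth.

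\subsection{What Is New in the Method}

Lemma 1 turns (\ref{key}) into control of all derivatives, and returns an expansion of the same form as the one it uses. Its constant $\kappa$ does not deteriorate from step to step. This is why a geometric series of steps can reach the critical point.

Several tools are borrowed. Adding an interaction scale by scale comes from hierarchical models \cite{Dyson,BS}. The Gaussian transformation with small and large fields is standard in rigorous renormalization \cite{GK,BY}. Appendix C uses the counting argument for the cut norm \cite{LS}. Classical exponents are known for long-range Ising ferromagnets, which have spin-flip symmetry \cite{AF}.

\subsection{Limits of the Result}

The potential is designed for the proof. It has a narrow well and many thin barriers. Its tail is $o(r^{-d})$, but we obtain no bound $r^{-d-\epsilon}$ of the kind in \cite{OA2}. The Theorem concerns a neighborhood of $T_c$ and does not cover the Sutherland or Lennard-Jones potentials. Classical exponents are the expected ones for slowly decaying attractions \cite{FMN}, so there is no conflict with the exponent near $1/3$ of real fluids \cite{Gugg}. We prove that each branch continues smoothly through the transition point. We do not claim the analytic continuation asserted in \cite{Gui}.

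\appendix

\section{Passing to Larger Blocks}

We use one grouping rule repeatedly. Consider a sum over collections of objects $o$, each with a connected support $\bar o$ made of blocks. Suppose each term, with its constraints, factorizes over the components $\gamma$ of the union of the supports, and is bounded by $\prod_oa(o)$. Suppose also that, for some $\eta<1$,
\begin{equation}
\sum_{o:\,\bar o\ni B}a(o)(e/\eta)^{\#\bar o}\le1\quad\text{for every block }B. \label{group}
\end{equation}
Then the total weight of the collections with union $\gamma$ is at most
\[
(\eta/e)^{\#\gamma}\prod_{\bar o\subset\gamma}\big[1+a(o)(e/\eta)^{\#\bar o}\big]\le\eta^{\#\gamma}.
\]
Compulsory objects of bounded size and weight, attached to the blocks of $\partial D$, only add a factor $C^{\#(\gamma\cap\partial D)}$.

\medskip\noindent\textbf{Lemma 4.} \emph{Let the model be regular at $t_0$, put $n_\Lambda=z\partial_zp_\Lambda$, and let $\eta>0$. For large multiples $R$ of $\ell$, and unions $D$ of $R$-blocks $B$,}
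\begin{equation}
Z_D=\exp\Big[p_\Lambda|D|+n_\Lambda\!\int_D\psi+\sum_{B\subset D}V_B(\psi)\Big]\sum_{Y\supset\partial D}\prod_\gamma w_R(\gamma). \label{reblock}
\end{equation}
\emph{The weights are analytic, local and covariant as in (\ref{poly}), and}
\[
|w_R(\gamma)|\le e^{CR^{d-1}\#(\gamma\cap\partial D)}\eta^{\#\gamma}.
\]
\emph{The function $V_B$ is analytic, is independent of $D$ and $\bar\omega$, depends on $\psi$ only in $B^+$, and satisfies $|V_B|\le CR^d$. If $\|\psi\|_B:=\sup_{B^+}(|\psi|+R|\nabla\psi|)\le\delta/2$, then}
\begin{equation}
\Big|V_B(\psi)-\int_B[p_\Lambda(t,\psi(x))-p_\Lambda-n_\Lambda\psi(x)]\,dx\Big|\le CR^{d-1}\|\psi\|_B^2. \label{local}
\end{equation}
\emph{The constants $C$ do not depend on $R$ or $\Lambda$.}

\medskip\noindent\emph{Proof.} In (\ref{poly}) let $Y_0$ be the union of the components that meet $\partial D$. Given $Y_0$, the other polymers form a gas in $D\setminus Y_0^+$, with the weights of the full torus. For small $\eta_d$ the Koteck\'y--Preiss theorem \cite{KP} writes its partition function as $\exp\sum_{X\subset D\setminus Y_0^+}\Phi_X(\psi)$. Here $X$ is connected, and $\Phi_X$ is analytic, covariant and depends on $\psi$ only in $X$. With $m_X=\sup|\Phi_X|$, for each $\ell$-block $\Delta$,
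\begin{equation}
\sum_{X\ni\Delta}e^{\#X}m_X\le1,\qquad
\sum_{\gamma\ni\Delta}\big(\eta_de^{1+2\cdot3^d}\big)^{\#\gamma}\le1. \label{KP}
\end{equation}
We fix $\eta_d$ so that both bounds hold.

Let $\Phi_X^{(1)}$ be the linear Taylor term of $\Phi_X$ at $\psi=0$, and $\Phi_X^{(2)}=\Phi_X-\Phi_X(0)-\Phi_X^{(1)}$. Share $\Phi_X$ among the blocks $\Delta$ of $X$:
\[
\Phi_{X,\Delta}=\Phi_X^{(1)}(\psi1_\Delta)+[\Phi_X(0)+\Phi_X^{(2)}(\psi)]/\#X.
\]
Cauchy's estimate gives $\sum_\Delta|\Phi_{X,\Delta}|\le5m_X\#X$. On the full torus at $\psi=0$ the one-point density is the constant $n_\Lambda$, by translation invariance. Hence the constant and linear parts of $q\ell^d+\sum_{X\ni\Delta}\Phi_{X,\Delta}$ are $p_\Lambda\ell^d$ and $n_\Lambda\int_\Delta\psi$. A connected $X$ that meets $D$ either lies in $D\setminus Y_0^+$ or meets $Y_0^+$. Therefore
\begin{align}
q|D|+\sum_{X\subset D\setminus Y_0^+}\Phi_X={}&p_\Lambda|D|+n_\Lambda\int_D\psi+\sum_{\Delta\subset D}\sum_{X\ni\Delta}\frac{\Phi_X^{(2)}}{\#X}\notag\\
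&-\sum_{X\cap Y_0^+\ne\emptyset}\ \sum_{\Delta\subset X\cap D}\Phi_{X,\Delta}. \label{share}
\end{align}

Call $X$ short if $\#X<R/\ell$, and long otherwise. Define
\[
V_B=\sum_{\Delta\subset B}\ \sum_{X\ni\Delta\ \rm short}\Phi_X^{(2)}/\#X.
\]
The short terms in the last line of (\ref{share}) contribute a factor at most $e^{2\cdot3^d\#Y_0}$. The terms of one long $X$ add up to a number $c_X$ with $|c_X|\le8m_X\#X$. Expand $\prod_X[1+(e^{c_X}-1)]$ over the long $X$.

The objects are the selected long sets and the components of $Y_0$. The support of an object consists of the $R$-blocks it meets, with two layers added. All terms then factorize. The boundary factors of (\ref{poly}) give $e^{CR^{d-1}}$ per boundary $R$-block. Each component of $Y_0$ covers a face of an $R$-block, so every object has size $k\ge R/\ell$, and its support has at most $C_dk\ell/R$ blocks. By (\ref{KP}), the sum in (\ref{group}) is at most
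\[
C(R/\ell)^d\sup_{k\ge R/\ell}ke^{-k}(e/\eta)^{C_dk\ell/R},
\]
which tends to zero. This proves (\ref{reblock}).

For a constant field $h$, covariance gives $\sum_{X\ni\Delta}\Phi_X^{(2)}(h)/\#X=\ell^d[p_\Lambda(t,h)-p_\Lambda-n_\Lambda h]$. For short $X$ and $x\in\Delta$, replacing $\psi$ by the constant $\psi(x)$ changes $\Phi_X^{(2)}$ by at most $Cm_X\#X\,\ell/R$. The long sets contribute $O(e^{-R/\ell})$. So the difference in (\ref{local}) is at most $CR^{d-1}$ on the ball $\|\psi\|_B\le\delta/2$. It is analytic and vanishes to second order at $\psi=0$. The Schwarz lemma gives (\ref{local}). $\square$

\medskip
In particular, (\ref{poly}) holds with any $\eta>0$ in place of $\eta_d$ if $\ell$ is enlarged and $\delta$ reduced. Indeed, for very small $\psi$ the numbers $e^{n_\Lambda\int_B\psi+V_B}-1$ can be treated as further objects, with supports $B^+$.

\section{Proof of Lemma 1}

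\emph{Preparation.} In both cases $0\le\partial_h^2p(t_0,0)\le\chi$. Choose $\delta_1\le\delta/8$ so that $|\partial_h^2p_\Lambda(t,h)|\le2\chi$ for complex $|h|\le2\delta_1$, complex $t$ near $t_0$, and large $\Lambda$. For large $R$, (\ref{local}) gives
\begin{equation}
|V_B(\phi)|\le2\chi R^d\|\phi\|_B^2\qquad\text{if }\|\phi\|_B\le2\delta_1. \label{small}
\end{equation}
In the attractive case, for real $t$ near $t_0$ with density $n(t)$,
\begin{equation}
p(t,h)\le p(t)+n(t)h+\chi h^2\qquad(h\in\mathbb R). \label{sub2}
\end{equation}
This follows from Taylor's formula for small $|h|$, from the Lipschitz bound for large $|h|$, and from (\ref{sub}) and continuity in between.

\emph{Centering.} Give the new model the fugacity
\begin{equation}
z'=z\exp[-\alpha n_\Lambda(t)+\alpha J_R(0)/2]. \label{shift}
\end{equation}
Regard configurations as counting measures. The new weight of a configuration $\omega$ in $D$ is its old weight times $e^{-\alpha n_\Lambda^2|D|/2}\exp\int Q$, where
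\[
Q=\frac\alpha2\big[(\varrho_R*(\omega+\bar\omega))^2-(\varrho_R*\bar\omega)^2-2n_\Lambda\varrho_R*\omega+n_\Lambda^21_D\big].
\]
From now on blocks have side $R$. The function $Q$ vanishes outside $D\cup\partial D$. On each block of $\partial D$ its integral is bounded by a constant $C_R$. On $D^\circ=D\setminus\partial D$ it equals $\frac\alpha2(\varrho_R*\omega-n_\Lambda)^2$. With real white noise $\xi$,
\[
\exp\int_{D^\circ}Q=\mathbb E\exp\Big[\sum_{x\in\omega}\phi(x)-n_\Lambda\int\phi\Big],\qquad
\phi=\sqrt\alpha\,\varrho_R*(1_{D^\circ}\xi).
\]
The field $\phi$ is supported in $D$. It is imaginary for a repulsive step.

Put $M_B^2=R^d\|\phi\|_B^2/|\alpha|$. This variable does not depend on $t$, and involves the noise only in $B^{++}$. After rescaling by $R$, Sobolev's inequality bounds $M_B$ by the $H^{d+1}$ norm of a centered Gaussian field on a fixed cube. The mean square of that norm is bounded in terms of $d$ and $\varrho$ alone. Hence $\mathbb Ee^{c_0M_B^2}\le2$ with $c_0=c_0(d,\varrho)>0$. Define
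\[
g_B=e^{4\kappa(1+M_B^2)}-1.
\]
The blocks can be split into $9^d$ classes, within each of which the $M_B$ are independent. H\"older's inequality gives, for every set $S$ of blocks,
\begin{equation}
\mathbb E\prod_{B\in S}g_B\le\prod_{B\in S}\|g_B\|_{9^d}\le\eta(\kappa)^{\#S}, \label{holder}
\end{equation}
where $\eta(\kappa)\to0$ as $\kappa\to0$, at a rate depending only on $d$ and $\varrho$.

\emph{Small and large fields.} Call $B$ large if $|\alpha(\beta_0)|M_B^2>\delta_1^2R^d$, and small otherwise. Let $D_1=D\setminus(\partial D)^+$, and sum over the set $\mathcal L$ of large blocks in $D_1$. Put $D'=D_1\setminus\mathcal L$ and $X=D\setminus D'$. Let $\tilde\phi$ equal $\phi$ on the union of the sets $B^+$ with $B$ small, and zero elsewhere. For $t$ near $t_0$ we always have $|\tilde\phi|\le2\delta_1$.

Fix the particles in $X$. They determine $Q$ on $\partial D$, together with $\bar\omega$. Integrate the particles in $D'$ by Lemma 4, with field $\tilde\phi+\psi$. The external field $\psi$ is now restricted to $\|\psi\|_\infty<R^{-d-1}$. Extract the overall factor $e^{q'|D|}$, with $q'=p_\Lambda-\alpha n_\Lambda^2/2$. Each block of $D'$ is left with the factor
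\[
1+f_B:=1_{\{B\ \rm small\}}\exp\Big[n_\Lambda\int_B\psi+V_B(\tilde\phi+\psi)\Big].
\]
On a small block, (\ref{small}) and Cauchy's estimate bound the exponent by $3\kappa M_B^2+C/R$. On a large block $f_B=-1$ and $g_B\ge1$. So $|f_B|\le g_B$ for large $R$.

Next consider the integral over the particles in $X$, including the factor $e^{-p_\Lambda|X|-n_\Lambda\int_X\phi}$. Taking absolute values replaces $t$ by $\bar t=(\re\beta,|z|)$ in the old weight. Cut each block into cubes of side about $\sqrt R$, bound the pairs joining different cubes, and replace the real part of the field in each cube by its supremum. The first inequality of (\ref{cube}) and the Lipschitz bound then give, for each block of $X$, a factor at most
\begin{align*}
&\exp\Big\{\int_B\big[p(\bar t,\re\phi)-\re(p_\Lambda+n_\Lambda\phi)\big]dx+o(R^d)(1+\|\phi\|_B)\Big\}\\
&\qquad\le\exp\big\{R^d\big[\chi\|\phi\|_B^2+\vartheta(1+\|\phi\|_B)\big]\big\}.
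\end{align*}
Here we used (\ref{sub2}) in the attractive case and $\re\phi=0$ in the repulsive case. The number $\vartheta$ can be made arbitrarily small by fixing a small complex neighborhood of $t_0$, independent of $R$, and taking $R$ and $\Lambda$ large.

Choose $\vartheta$ much smaller than $\chi\min(\delta_1,\delta_1^2)$. Then a block of $\mathcal L$ contributes at most $e^{3\kappa M_B^2}\le g_B$. This remains true after it absorbs the factors $e^{CR^{d-1}}$ of the neighboring blocks of $\partial D'$, because $M_B^2$ is at least of order $R^d$. A block of $D\setminus D_1$ contributes at most $C_R(1+g_B)$, including the terms $Q$ and the remaining boundary factors.

\emph{The new polymers.} Expand $\prod(1+f_B)$, selecting a set $S\subset D'$. A term is now labelled by $\mathcal L$, $S$ and the set $Y'$ from Lemma 4. It is bounded by
\[
\eta^{\#Y'}\prod_{B\in\mathcal L\cup S}g_B\prod_{B\subset D\setminus D_1}C_R(1+g_B),
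\]
where $\eta$ is as small as we wish. Let $Y$ be $\mathcal L\cup S\cup Y'\cup\partial D$ with five layers added. Different components of $Y$ involve independent noise and noninteracting parts of $X$. So the expectation factorizes, and each factor depends only on the data inside its component.

By (\ref{holder}), condition (\ref{group}) holds with $\eta_d$ once $\kappa$ and $\eta$ are small. This choice of $\kappa$ depends only on $d$ and $\varrho$. We obtain (\ref{poly}) for the new model, with block side $R$ and exponent $q'$. The weights are analytic, since the division into small and large blocks does not depend on $t$ or $\psi$.

For $D=\Lambda$, (\ref{KP}) shows that the new pressure is $q'+O(R^{-d})$. As $\Lambda$ and then $R$ tend to infinity, this relation and (\ref{shift}) become
\[
z'=ze^{-\alpha n},\qquad p'=p-\alpha n^2/2,
\]
uniformly on a fixed complex neighborhood. At $t_0$ we have $\partial z'/\partial z=e^{-\alpha n}(1-\alpha\partial_h^2p)>0$. So (\ref{shift}) can be inverted on a fixed neighborhood, and the new states are regular. The limiting free energy is $n\ln z'-p'=F-\alpha n^2/2$. $\square$

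\section{Proofs of Lemmas 2 and 3}

\emph{Proof of Lemma 2.} The Fourier transform of $b_j-b$ is $\int(b_j-b)(r)\,\Omega(|k|r)\,r^{d-1}dr$, where $\Omega$ is the transform of surface measure on the unit sphere. Since $d\ge2$, $\Omega$ vanishes at infinity. So the integral is small for large $|k|$, uniformly in $j$. For bounded $|k|$ it tends to zero uniformly, by weak convergence and equicontinuity. Plancherel's theorem gives numbers $\epsilon_j\to0$ with
\begin{equation}
\Big|\iint(b_j-b)(x-y)\,\phi_1(x)\phi_2(y)\,dx\,dy\Big|\le\epsilon_j\|\phi_1\|_2\|\phi_2\|_2. \label{cut}
\end{equation}
In a fixed bounded region, replace the factors $b_j$ by $b$ one pair at a time. When all other particles are fixed, the remaining factors form a product of a function of $x$ and a function of $y$. By (\ref{cut}) each replacement costs $O(\epsilon_j)$, and the hard core bounds the number of pairs. Thus $Z_l$ converges for each $l$, and (\ref{cube}) gives $p_j\to p$.

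For regularity, take (\ref{poly}) for $b$ with a very small $\eta$. An edge $e$ is an unordered pair of equal or touching blocks of $D$. Write the product of the factors $b_j$ over the particle pairs belonging to $e$ as the corresponding product of factors $b$, plus a remainder $f_e$. Pairs involving $\bar\omega$ keep the factor $b_j$. Expand, selecting a set $S$ of edges that carry $f_e$.

Let $\bar S$ be the union of their blocks, and $X=D\cap(\partial D\cup\bar S^+)$. Fix the particles in $X$ and use (\ref{poly}) in $D'=D\setminus X$, with polymer set $Y'$. The blocks of $\bar S$ do not touch $D'$, so these old weights do not depend on the particles in $\bar S$.

Choose at least $\#S/C_d$ edges of $S$ such that the blocks of different chosen edges do not touch. Fix all other particles in $X$. The integrals over the chosen edges factorize. Each is at most $C\epsilon_j$, by the replacement argument applied to $f_e$; the boundedly many neighboring factors $f_{e'}$ are first written as differences of products. All remaining integrals are bounded by a constant per block of $X$. Hence a term is bounded by
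\[
C^{\#\partial D}\big(C\epsilon_j^{1/C_d}\big)^{\#S}\eta^{\#Y'}.
\]
The term and this bound factorize over the components of $Y'\cup\bar S\cup\partial D$ with three layers added. For large $j$, (\ref{group}) gives (\ref{poly}) for $b_j$, with constants independent of $j$. Vitali's theorem now gives $p_j\to p$ on a fixed complex neighborhood. $\square$

\medskip
\emph{Proof of Lemma 3.} Let $4\sigma<r_0$. In an allowed configuration, being at distance at most $2\sigma$ is an equivalence relation. Call its classes molecules. Almost surely they have at most $\nu$ atoms. Different molecules are at least $r_0$ apart, which gives the density bound.

Describe a molecule by the position of its lexicographically first atom and by a mark: its size $k$ and its shape in units of $\sigma$. Molecules of size $k$ have fugacity $K_kz^k$, where
\[
K_k=c_k\,\sigma^{d(k-1)}e^{\beta\varepsilon k(k-1)/2},\qquad c_1=1,\quad c_k>0.
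\]
The constants $c_k$ and the distribution of shapes do not depend on $\sigma$ or $\beta$. Choose $\varepsilon$ so that $K_\nu=K$ at $\beta=1$. For $1<k<\nu$ we then have $K_k=O(\sigma^{d(k-1)(1-k/\nu)})\to0$ at $\beta=1$. Treat $(z,K_2,\dots,K_\nu)$ as independent complex parameters near $(z_0,0,\dots,0,K)$, with $0\le z_0\le z_1$.

First let the molecules interact by the factor $1-1_E$ between their positions. A field $\psi$ depending on position and mark can be averaged over the marks. The result is the point model with local fugacity $\sum_kK_kz^k\langle e^\psi\rangle_k$. This equals $\zeta e^{\tilde\psi}$, where $\zeta=\sum_kK_kz^k$ and $\tilde\psi$ is small and analytic, also at $z=0$. So this marked gas has the expansion (\ref{poly}) with any $\eta$, and its pressure is $\pi(\zeta)$.

The true factor between two molecules is the product of $1-1_E$ over pairs of their atoms. It differs from the previous factor only when the distance of the positions is within $4\sigma$ of an end point of $E$. So (\ref{cut}) holds, with the marks integrated, and with a constant $O(\sigma)$. The positions keep the hard core $r_0$, so (\ref{cube}) holds uniformly in $\sigma$. The proof of Lemma 2 used only (\ref{cube}), (\ref{poly}), (\ref{cut}) and bounded pair factors with a hard core. It therefore gives (\ref{poly}) for the true marked gas, again with any prescribed $\eta$, and the stated convergence of the pressure.

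It remains to return to atoms, at fixed $\sigma$. For $\beta$ close enough to $1$, the $K_k$ stay in the allowed neighborhood. Given $D$ and $\bar\omega$, group the atoms of $D$ into molecules, and fix those with positions in $X=D\cap(\partial D)^+$. Their integral, including the interaction with $\bar\omega$ and the condition that their atoms lie in $D$, costs a constant per block of $X$. The other molecules lie inside $D$ and do not interact with $\bar\omega$. They form the marked gas in $D\setminus X$, with field equal to the sum of $\psi$ over the atoms. Apply its expansion, and add two layers to the polymers and to $\partial D$. The grouping rule gives (\ref{poly}) for the atoms. $\square$

\end{document}
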